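\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\bs}{\mathrm{BS}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\m}{\bm{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sch}{/\!\!/}

\begin{document}

\title{On groups measure equivalent to Baumslag-Solitar groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The measure equivalence class of the Baumslag-Solitar group $\bs(2,3)$ is described among all countable groups. It consists of the nonamenable, weakly amenable groups having an amenable commensurated subgroup whose Schlichting completion is nonunimodular and treeable. The main step is a general rigidity theorem, which constructs a commensurated subgroup of an unknown group from a measure equivalence coupling. We also describe the class of $H\times \Z$ for every acylindrically hyperbolic group $H$.
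\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Measure equivalence was introduced by Gromov as a measured counterpart of quasi-isometry. For either relation, a family of groups raises two problems. The classification problem asks which members of the family are equivalent, and the rigidity problem asks for all groups equivalent to a given member.

Consider the Baumslag-Solitar groups $\bs(p,q)=\langle\, a,\,t\mid ta^pt^{-1}=a^q\,\rangle$ with $2\leq |p|<|q|$. Whyte \cite{whyte} showed that they are all quasi-isometric, and Mosher-Sageev-Whyte \cite{msw} showed that a finitely generated group quasi-isometric to them splits as a finite graph of virtually cyclic groups. On the measured side, Kida \cite{kida-bs} showed that they are not measure equivalent to $F_2\times\Z$, and in \cite{kida-tree} he found a treeing behind their actions. Recently Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel \cite{gpttw} solved the classification problem by showing that these groups are all measure equivalent. The aim of this paper is to solve the rigidity problem.

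A subgroup $B$ of a countable group $\Lambda$ is \textit{commensurated} if it is commensurable with each of its conjugates. The closure of the image of $\Lambda$ in $\mathrm{Sym}(\Lambda/B)$ is then a locally compact group, called the \textit{Schlichting completion} and denoted by $\Lambda\sch B$. If $B$ is normal, this is the quotient group. Its modular function restricts to the \textit{modular homomorphism} $\m\colon\Lambda\to\Q_+^*$,
\[\m(\lambda)=\frac{[B:B\cap\lambda B\lambda^{-1}]}{[\lambda B\lambda^{-1}:B\cap\lambda B\lambda^{-1}]}.\]
We call two countable groups \textit{orbit equivalent} if they have orbit equivalent free p.m.p.\ (probability-measure-preserving) actions.

\begin{thm}\label{thm-main}
Let $2\leq|p|<|q|$. For a countable group $\Lambda$, the following conditions are equivalent:
\begin{enumerate}
\item[(1)] $\Lambda$ is measure equivalent to $\bs(p,q)$.
\item[(2)] $\Lambda$ is orbit equivalent to $\bs(p,q)$.
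\item[(3)] $\Lambda$ is nonamenable and weakly amenable, and has an amenable commensurated subgroup $B$ such that $\Lambda\sch B$ is nonunimodular and treeable.
\end{enumerate}
\end{thm}

Nothing is assumed about $\Lambda$ or about the coupling. The theorem has purely algebraic consequences.

\begin{cor}\label{cor-main}
Let $\Lambda$ be a countable group measure equivalent to $\bs(2,3)$. Then the following assertions hold:
\begin{enumerate}
\item[(i)] $\Lambda$ surjects onto $\Z$.
\item[(ii)] $\Lambda$ is not linear over any field of characteristic zero.
\item[(iii)] For every $B$ as in Theorem \ref{thm-main}, the group $\ker\m$ is orbit equivalent to $F_\infty\times\Z$.
\end{enumerate}
\end{cor}

Assertion (iii) contains the main theorem of \cite{kida-tree}. It also gives the extension of that theorem to generalized Baumslag-Solitar groups of rank one, which was expected there.

The main difficulty in Theorem \ref{thm-main} is to find $B$. A coupling carries the subgroup $\langle a\rangle$ only to a subgroupoid of a translation groupoid of $\Lambda$, and in general such a subgroupoid need not come from a subgroup. We overcome this under a cohomological assumption.

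\begin{thm}\label{thm-rigid}
Let $\Gamma$ be a countable group and $A<\Gamma$ an amenable commensurated subgroup such that $H_b^n(\Gamma,\ell^2(\Gamma/A))\neq0$ for some $n$. Then every countable group $\Lambda$ measure equivalent to $\Gamma$ has an amenable commensurated subgroup $B$ such that
\begin{enumerate}
\item[(i)] $\Lambda\sch B$ is measure equivalent to $\Gamma\sch A$,
\item[(ii)] $B$ is infinite if and only if $A$ is infinite, and
\item[(iii)] every amenable commensurated subgroup of $\Lambda$ is virtually contained in $B$.
\end{enumerate}
\end{thm}

This also applies to the groups $\bs(p,\pm p)$ with $p\geq2$, which are commensurable with $F_2\times\Z$, and to many other products. Let us say that $\Lambda$ is \textit{hyperfinite along} $B$ if for every finite $F\subset\Lambda$ and every $\ve>0$, there is a left-invariant random partition of $\Lambda$ such that almost surely every cell meets every coset $\lambda B$ in a finite set, and $F$ lies in a single cell with probability more than $1-\ve$. This condition implies that $B$ is amenable.

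\begin{thm}\label{thm-product}
Let $H$ be a countable group with $H_b^n(H,\ell^2(H))\neq0$ for some $n$, e.g., an acylindrically hyperbolic group \cite{ho}. A countable group $\Lambda$ is measure equivalent to $H\times\Z$ if and only if it is hyperfinite along an infinite commensurated subgroup $B$ such that $\Lambda\sch B$ is measure equivalent to $H$.

If $H$ is $F_2$ or $F_\infty$, then hyperfiniteness along $B$ may be replaced by the condition that $B$ is amenable and $\Lambda$ is weakly amenable.
\end{thm}

These descriptions are relative to the measure equivalence class of the completion. We do not give an algebraic characterization of treeable groups.

Let us mention the closest earlier work. Monod-Shalom \cite{ms-oe} showed that if two measure equivalent groups are \textit{both} extensions of torsion-free groups in their class $\mathcal{C}_{\mathrm{reg}}$ with amenable kernel, then the quotients are measure equivalent. We use their induction of bounded cohomology. Kida \cite{kida-bs} analyzed the subgroupoid coming from $\langle a\rangle$ and deduced restrictions on groups measure equivalent to $\bs(p,q)$. Houdayer-Raum \cite{hr} used Schlichting completions to study couplings of these groups. Studying an unknown group through a self-coupling of the known one is Furman's method \cite{furman-me}. Our locally compact group in Section \ref{sec-rigid} is analogous to Hrushovski's model of an approximate group \cite{hru}, and we use a theorem of Breuillard-Gelander much as Bader-Furman-Sauer \cite{bfs} do for lattices.

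In the converse direction, splitting results were proved by Kida for central subgroups \cite{kida-split}, \cite{kida-tree}. Generalized Baumslag-Solitar groups of rank one are virtually lattices in groups of the form $G\ltimes\R$ by Cornulier-Valette \cite{cv}, and this is how they are treated in \cite{gpttw}. For a general $\Lambda$, we construct a measurable substitute for this embedding. Our use of weak amenability adapts Ozawa's argument for normal subgroups \cite{ozawa}.

The paper is organized as follows. Section \ref{sec-pre} collects preliminaries. In Section \ref{sec-rigid}, we prove Theorem \ref{thm-rigid}. In Section \ref{sec-wa}, we derive hyperfiniteness along $B$ from weak amenability and treeability. In Section \ref{sec-split}, we prove a general splitting result and deduce the remaining statements.

\section{Completions and measure equivalence}\label{sec-pre}

All measure spaces are standard, and relations among measurable sets and maps are understood up to null sets. For a set $V$, we denote by $\Fin(V)$ the set of its nonempty finite subsets. We refer to \cite{furman} for couplings of countable groups and their indices.

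\subsection{Locally compact groups}

Two lcsc (locally compact second countable) groups $G$ and $H$ are \textit{measure equivalent} if there is a Borel $(G\times H)$-space $S$ with an invariant measure class such that each of $G$ and $H$ acts freely with a Borel transversal, and the induced classes on $S/G$ and $S/H$ contain probability measures invariant under $H$ and $G$, respectively. This is an equivalence relation. It extends the usual one for unimodular groups, and it preserves amenability and unimodularity \cite{kkr}. A group is measure equivalent to its quotient by a compact normal subgroup.

An lcsc group is \textit{treeable} if it has a free p.m.p.\ action whose cross-section equivalence relation is treeable. Treeability is invariant under measure equivalence, and closed subgroups of the automorphism group of a locally finite tree are treeable \cite{cgmtd}, \cite{gpttw}.

If $K<G$ is a compact open subgroup and $G$ acts freely on $Z$, then $K\backslash Z$ serves as a cross-section. Two consequences will be used when $G$ is treeable. First, pulling a treeing back under the maps $gK\mapsto Kg^{-1}z$, we obtain a $G$-invariant random tree with vertex set $G/K$. Second, every subgroup containing $K$ is treeable, since subrelations of treeable relations are treeable \cite{gaboriau}.

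\begin{thm}[\cite{gpttw}]\label{thm-gpttw}
All nonamenable, nonunimodular, treeable lcsc groups are measure equivalent. A nonamenable, unimodular, treeable lcsc group is measure equivalent to $F_2$ or to $F_\infty$.
\end{thm}

For an lcsc group $G$ with modular function $\Delta_G$, let $\hat G=G\ltimes\R$ be the group with the product $(g,s)(g',s')=(gg',s+\Delta_G(g)s')$. It is unimodular. Assertion (i) below is a reduction used in \cite{gpttw}.

\begin{lem}\label{lem-hat}
Let $G$ be an lcsc group. Then the following assertions hold:
\begin{enumerate}
\item[(i)] If $G$ is measure equivalent to $H$, then $\hat G$ is measure equivalent to $\hat H$.
\item[(ii)] Any two countable groups measure equivalent to $\hat G$ are orbit equivalent.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be a coupling of $G$ and $H$. On $S\simeq G\times S/G$, let $m_1$ be the product of a right Haar measure and the invariant probability measure. Define $m_2$ similarly using $H$. Then $\iota=dm_2/dm_1$ satisfies $\iota(ghs)=\Delta_G(g)\Delta_H(h)^{-1}\iota(s)$. The formulas
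\[(g,a)(s,t)=(gs,\,\Delta_G(g)t+a),\qquad (h,a)(s,t)=(hs,\,t-\iota(hs)a)\]
therefore define commuting actions of $\hat G$ and $\hat H$ on $S\times\R$. The quotients are $S/G$ and $S/H$, and assertion (i) follows.

For assertion (ii), take ergodic couplings $\Omega_i$ of $\hat G$ with countable groups $\Lambda_i$ for $i=1,2$, and let $\Omega=(\Omega_1\times\Omega_2)/\hat G$. Dilations of $\R$ are automorphisms of $\hat G$ scaling its Haar measure by any positive number. After twisting $\Omega_1$ by one of them, we may assume that $\Omega$ has index $1$.

An invariant subset of $\Omega$ corresponds to a $\hat G$-invariant subset $D$ of the probability space $\Omega_1/\Lambda_1\times\Omega_2/\Lambda_2$. By ergodicity, almost all slices of $D$ in either direction have the same measure as $D$. Hence the subset occupies the same proportion of $\Omega/\Lambda_1$ and of $\Omega/\Lambda_2$. Thus almost every ergodic component of $\Omega$ has index $1$, which implies orbit equivalence \cite{furman}.
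\end{proof}

\subsection{Random partitions}

For a partition $P$, we denote by $P(x)$ the cell containing $x$. Let $w$ be a left coset of $B$ in $\Lambda$. Its stabilizer $\Lambda_w$ acts on $w$ simply transitively. If $P$ is a random partition of $w$ into finite sets and $f\geq0$ is a random function on $w$, with $\Lambda_w$-invariant joint law, then the mass-transport principle gives
\begin{equation}\label{eq-mtp}
\EE\Bigl[\frac{1}{|P(x)|}\sum_{y\in P(x)}f(y)\Bigr]=\EE[f(x)]\qquad (x\in w).
\end{equation}

\section{Construction of commensurated subgroups}\label{sec-rigid}

Throughout this section, let $\Gamma$ and $A$ be as in Theorem \ref{thm-rigid}. We set $V=\Gamma/A$ with base point $o$. Since $A$ is commensurated, for all finite $V_1\subset V$ and all $v\in V$,
\begin{equation}\label{eq-finite}
\text{the set }\{\,\gamma v\mid\gamma\in\Gamma,\ \gamma V_1\cap V_1\neq\emptyset\,\}\text{ is finite.}
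\end{equation}

\subsection{Equivariant maps}

The following lemma is the only place where bounded cohomology is used.

\begin{lem}\label{lem-map}
Let $\Sigma$ be a coupling of $\Gamma$ with a countable group $\Gamma'$, and let $A'<\Gamma'$ be an amenable commensurated subgroup. Then there exists a $\Gamma$-equivariant, $A'$-invariant measurable map $\Sigma\to\Fin(V)$.
\end{lem}

\begin{proof}
Let $\Sigma_0$ be the largest $(\Gamma\times A')$-invariant set on which such a map exists. Suppose that $A''<A'$ has finite index and that $\Phi$ is a $\Gamma$-equivariant, $A''$-invariant map on a $(\Gamma\times A'')$-invariant set $D$. Then
\[\sigma\mapsto\bigcup\{\,\Phi(a\sigma)\mid a\in A',\ a\sigma\in D\,\}\]
is an $A'$-invariant map from $A'D$ to $\Fin(V)$, and hence $D\subset\Sigma_0$. It follows that $\Sigma_0$ depends only on the commensurability class of $A'$, and so it is $\Gamma'$-invariant. Passing to its complement, we suppose toward a contradiction that $\Sigma_0$ is null.

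Let $\calm=L^\infty(\Sigma,\ell^2(V))^\Gamma$, which is a dual Banach $\Gamma'$-module. No nonzero $f\in\calm$ is fixed by a subgroup commensurable with $A'$. Indeed, assigning to $\sigma$ the set on which $|f(\sigma)|$ is maximal would show that the support of $f$ lies in $\Sigma_0$. Therefore $\ell^\infty((\Gamma'/A')^{k+1},\calm)^{\Gamma'}=0$ for all $k$. Since $A'$ is amenable, these spaces compute the bounded cohomology of $\Gamma'$ \cite[Theorem 7.5.3]{monod}. Thus $H_b^k(\Gamma',\calm)=0$ for all $k$.

It remains to see that the induction $H_b^k(\Gamma,\ell^2(V))\to H_b^k(\Gamma',\calm)$ of \cite{ms-oe} is injective in every degree. Let $\kappa\colon\Sigma\to\Gamma$ be a $\Gamma$-equivariant map and $\kappa'\colon\Sigma\to\Gamma'$ a $\Gamma'$-equivariant map. Normalize the measure of $\Sigma/\Gamma'$. On homogeneous bounded cochains, we have the chain maps
\begin{align*}
I\alpha(g_0,\ldots,g_k)(\sigma)&=\alpha(\kappa(g_0^{-1}\sigma),\ldots,\kappa(g_k^{-1}\sigma)),\\
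R\beta(\gamma_0,\ldots,\gamma_k)&=\int_{\Sigma/\Gamma'}\beta(\kappa'(\gamma_0^{-1}\sigma),\ldots,\kappa'(\gamma_k^{-1}\sigma))(\sigma)\,d\sigma.
\end{align*}
Put $u_\sigma(\gamma)=\kappa(\kappa'(\gamma^{-1}\sigma)^{-1}\sigma)$. This is $\Gamma'$-invariant in $\sigma$ and satisfies $u_{\gamma\sigma}(\gamma\gamma_0)=\gamma u_\sigma(\gamma_0)$. We have $RI\alpha(\gamma_0,\ldots,\gamma_k)=\int\alpha(u_\sigma(\gamma_0),\ldots,u_\sigma(\gamma_k))\,d\sigma$. Hence the prism operator
\[\alpha\mapsto\sum_{i=0}^{k-1}(-1)^i\int_{\Sigma/\Gamma'}\alpha(\gamma_0,\ldots,\gamma_i,u_\sigma(\gamma_i),\ldots,u_\sigma(\gamma_{k-1}))\,d\sigma\]
is a bounded equivariant homotopy between $RI$ and the identity.
\end{proof}

\subsection{Bounded subsets and a locally compact group}

In the rest of this section, we fix a coupling $\Omega$ of $\Gamma$ with $\Lambda$. Let $X\subset\Omega$ be a fundamental domain for $\Gamma$, with normalized measure $\mu$. The p.m.p.\ action of $\Lambda$ on $X$ and the cocycle $c\colon\Lambda\times X\to\Gamma$ are defined by $\lambda\cdot x=c(\lambda,x)\lambda x\in X$. We identify $Y=\Omega/A$ with $X\times V$ via $(x,\gamma A)\mapsto A\gamma^{-1}x$. Then $\Lambda$ acts on $Y$ by
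\[\lambda(x,v)=(\lambda\cdot x,\,c(\lambda,x)v),\]
preserving the product $\nu$ of $\mu$ and the counting measure. Let $\pi$ be the associated unitary representation on $L^2(Y)$.

We apply Lemma \ref{lem-map} to the self-coupling $(\Omega\times\Omega)/\Lambda$ of $\Gamma$ and to $A'=A$. Restricting the first variable to $X$, we obtain a map $\Phi\colon X\times Y\to\Fin(V)$ such that
\begin{equation}\label{eq-Phi}
\Phi(\lambda\cdot x,\lambda y)=c(\lambda,x)\Phi(x,y).
\end{equation}
For $y\in Y$, let $F(y)\in L^2(X\times V)=L^2(Y)$ be the unit vector
\[F(y)(x,v)=|\Phi(x,y)|^{-1/2}\,1_{\Phi(x,y)}(v).\]
Then $F(\lambda y)=\pi(\lambda)F(y)$. Let $\calh$ be the closed span of the vectors $\xi_D=\int_DF\,d\nu$, where $D$ runs through the measurable subsets of the sets $X\times\{v\}$. The subspace $\calh$ is invariant and contains $F(y)$ for almost every $y$. Let $\rho$ be the restriction of $\pi$ to $\calh$.

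We call a subset $S\subset\Lambda$ \textit{bounded} if for every $\delta>0$, there is a finite $V_1\subset V$ such that
\[\mu(\{\,x\mid c(\lambda,x)o\in V_1\,\})>1-\delta\quad\text{for all }\lambda\in S.\]
By (\ref{eq-finite}), one may replace $o$ by any point of $V$. One may also replace the condition $c(\lambda,x)o\in V_1$ by $c(\lambda,x)V_1\cap V_1\neq\emptyset$.

The first assertion of the next lemma says that if the cocycle stays finite on a definite part of $X$, then it stays finite on nearly all of $X$.

\begin{lem}\label{lem-bounded}
The following assertions hold:
\begin{enumerate}
\item[(i)] Let $V_0\subset V$ be finite, $Y_0=X\times V_0$ and $\ve>0$. Then the set
\[S(V_0,\ve)=\{\,\lambda\in\Lambda\mid\nu(Y_0\cap\lambda^{-1}Y_0)\geq\ve\,\}\]
is bounded.
\item[(ii)] If $S$ is bounded, then $\rho(S)\xi$ is norm-precompact for every $\xi\in\calh$.
\end{enumerate}
\end{lem}

\begin{proof}
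Given $\delta>0$, choose a finite $V_1\subset V$ such that the set $Z$ of all $(x,y)\in X\times Y_0$ with $\Phi(x,y)\not\subset V_1$ has measure less than $\delta\ve/2$. Let $\lambda\in S(V_0,\ve)$. If $c(\lambda,x)V_1\cap V_1=\emptyset$, then by (\ref{eq-Phi}), for every $y\in Y_0\cap\lambda^{-1}Y_0$, one of $(x,y)$ and $(\lambda\cdot x,\lambda y)$ belongs to $Z$. By Fubini's theorem, the set of such $x$ has measure less than $\delta$. Assertion (i) follows.

For assertion (ii), we may assume $\xi=\xi_D$. Given $\delta>0$, choose a finite $V_1$ such that $Y_1=X\times V_1$ satisfies $\nu(\lambda D\setminus Y_1)<\delta$ for all $\lambda\in S$. Then $\rho(\lambda)\xi_D=\int_{\lambda D}F\,d\nu$ is within $\delta$ of $\int_{\lambda D\cap Y_1}F\,d\nu$. The latter vectors form a precompact set, because the operator $L^2(Y_1)\to\calh$, $f\mapsto\int fF\,d\nu$ is Hilbert-Schmidt.
\end{proof}

\begin{prop}\label{prop-L}
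The closure $L$ of $\rho(\Lambda)$ in the unitary group of $\calh$ is locally compact, and the matrix coefficients of $\calh$ vanish at infinity on $L$. A subset $S\subset\Lambda$ is bounded if and only if $\rho(S)$ is relatively compact in $L$.
\end{prop}

\begin{proof}
Let $M$ be the closure of $\rho(\Lambda)$ in the weak operator topology. It is compact and metrizable. If a sequence $(\lambda_i)$ eventually leaves every set $S(V_0,\ve)$, then $\pi(\lambda_i)\to0$ weakly. Hence if $\rho(\lambda_i)\to T\neq0$ weakly, a subsequence of $(\lambda_i)$ is bounded by Lemma \ref{lem-bounded} (i). Along it the convergence is strong by Lemma \ref{lem-bounded} (ii), and $T$ is an isometry. The same applies to $T^*=\lim\rho(\lambda_i^{-1})$, so $T$ is unitary.

The weak and strong topologies agree on unitaries, and thus $L=M\setminus\{0\}$. This proves the first sentence of the proposition.

If $S$ is bounded, then $0$ is not in the weak closure of $\rho(S)$ by Lemma \ref{lem-bounded} (ii). Conversely, if $0$ is not in that closure, then $S$ is contained in some $S(V_0,\ve)$.
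\end{proof}

\subsection{A compact open subgroup}

At this point $L$ might be connected. To exclude this, we use the following theorem of Breuillard-Gelander \cite[Section 1.2]{bg}: if a countable subgroup of a locally compact group acts amenably on that group by left multiplication, then it has a relatively open subgroup which is amenable as an abstract group.

\begin{lem}\label{lem-amen}
The group $\ker\rho$ is amenable, and the action of $\rho(\Lambda)$ on $L$ is amenable.
\end{lem}

\begin{proof}
Choose a measurable section $s\colon Y\to\Omega$, a $\Lambda$-equivariant map $\kappa\colon\Omega\to\Lambda$ and a right F\o lner sequence $(A_n)$ of $A$. Let $p_n(y)$ be the average of the Dirac measures at $\kappa(as(y))$ over $a\in A_n$. Since $s(\lambda y)\in A\lambda s(y)$, we have $\|p_n(\lambda y)-\lambda p_n(y)\|_1\to0$.

Fix a relatively compact open neighborhood $U$ of the identity in $L$. For $g\in L$, the set $S_g=\rho^{-1}(gU)$ is nonempty and bounded. Let $\eta_g$ be the vector of minimal norm in the closed convex hull of $\pi(S_g)1_{X\times\{o\}}$ in $L^2(Y)$. It is the limit of the corresponding vectors for $S_g\cap\Lambda_k$, where $(\Lambda_k)$ is an exhaustion of $\Lambda$ by finite sets. Hence it depends measurably on $g$. We also have $\eta_{\rho(\lambda)g}=\pi(\lambda)\eta_g$.

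Since $S_g$ is bounded, for every $\delta>0$ all members of the convex hull have integral at least $1-\delta$ over one set of finite measure. Therefore $\eta_g$ is a probability density. The probability measures $q_n(g)=\int_Y\eta_g(y)p_n(y)\,d\nu(y)$ on $\Lambda$ satisfy
\[\|q_n(\rho(\lambda)g)-\lambda q_n(g)\|_1\leq\int_Y\eta_g(y)\,\|p_n(\lambda y)-\lambda p_n(y)\|_1\,d\nu(y)\to0\]
for all $g$ and $\lambda$. This Reiter condition implies both assertions.
\end{proof}

\begin{prop}\label{prop-B}
There is a compact open subgroup $O<L$ such that $B=\rho^{-1}(O)$ is amenable and commensurated. Every amenable commensurated subgroup of $\Lambda$ is virtually contained in $B$. Moreover, with $W=\Lambda/B$, there exist
\begin{itemize}
\item a $\Gamma$-equivariant, $B$-invariant measurable map $\Psi_V\colon\Omega\to\Fin(V)$, and
\item a $\Lambda$-equivariant, $A$-invariant measurable map $\Psi_W\colon\Omega\to\Fin(W)$.
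\end{itemize}
\end{prop}

\begin{proof}
We first note that every amenable commensurated subgroup $B'<\Lambda$ is bounded. Indeed, the map $\Psi\colon\Omega\to\Fin(V)$ given by Lemma \ref{lem-map} satisfies $c(b,x)\Psi(x)=\Psi(b\cdot x)$ for $b\in B'$. If $\Psi(x)\subset V_1$ outside a subset of $X$ of measure $\delta$, then $c(b,x)V_1\cap V_1\neq\emptyset$ outside a set of measure at most $2\delta$.

By Lemma \ref{lem-amen} and the Breuillard-Gelander theorem, $\rho(\Lambda)$ has a relatively open amenable subgroup. Its closure $O$ is open in $L$ and meets $\rho(\Lambda)$ in that subgroup. By van Dantzig's theorem, we may shrink $O$ so that $O/L^\circ$ is compact and open in $L/L^\circ$, where $L^\circ$ is the identity component. Then $O$ is commensurated in $L$. Thus $B=\rho^{-1}(O)$ is amenable and commensurated, and hence bounded. Since $\rho(B)$ is dense in $O$, Proposition \ref{prop-L} shows that $O$ is compact. Every bounded set is therefore covered by finitely many cosets of $B$. This proves the first two assertions.

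The map $\Psi_V$ is given by Lemma \ref{lem-map}. To define $\Psi_W$, identify $W$ with $L/O$ and choose a dense sequence $(\xi_j)$ in the unit sphere of $\calh$. For a unit vector $\xi$, the sets $\{\,gO\mid g\in L,\ |\langle\xi,g\xi_j\rangle|>1/2\,\}$ are finite by Proposition \ref{prop-L}. Assigning to $\xi$ the first nonempty one defines an $L$-equivariant Borel map from the unit sphere to $\Fin(W)$. Let $\Psi_W$ be its composition with $F\colon\Omega/A\to\calh$.
\end{proof}

\subsection{Comparison of the two pairs}

\begin{lem}\label{lem-transfer}
The group $B$ is infinite if and only if $A$ is infinite. If $\Gamma$ is hyperfinite along $A$, then $\Lambda$ is hyperfinite along $B$.
\end{lem}

\begin{proof}
We choose the fundamental domain $X$ anew so that $o\in\Psi_V(x)$ for all $x\in X$. Define $f_x\colon\Lambda\to\Gamma$ by $f_x(\lambda)=c(\lambda^{-1},x)^{-1}$, that is, by $\lambda^{-1}x\in f_x(\lambda)X$. This map is finite-to-one, because almost every $\Lambda$-orbit meets a set of finite measure in a finite set. For $b\in B$, we have $f_x(b)o\in\Psi_V(x)$. Hence $f_x(B)$ lies in finitely many left cosets of $A$. In particular $B$ is finite if $A$ is finite. The converse follows in the same way from $\Psi_W$.

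Let $P$ be an invariant random partition of $\Gamma$ whose cells meet the cosets of $A$ in finite sets. Pull it back under $f_x$, where $x$ has law $\mu$ and is independent of $P$. The resulting partition is $\Lambda$-invariant since $f_{\lambda\cdot x}(\lambda\lambda')=c(\lambda,x)f_x(\lambda')$. Its cells meet $B$ in finite sets, and by invariance the same holds for every coset. Finally, the image of a given finite subset of $\Lambda$ under $f_x$ lies in a fixed finite subset of $\Gamma$ with probability close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
Only assertion (i) remains. Put $H=\Gamma\sch A$ and $G=\Lambda\sch B$. Let $I_V$ be the space of injective maps $V\to[0,1]$ with the product measure, and define $I_W$ similarly. The group $H\times G$ acts on
\[S=\Fin(V)^W\times\Fin(W)^V\times I_V\times I_W.\]
The action of $H$ is free. It admits an equivariant Borel map $S\to V$: evaluate the first coordinate at $B$ and take the point of least label. Since stabilizers of points of $V$ are compact, the action has a Borel transversal. The same holds for $G$.

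The space $\Omega'=\Omega\times I_V\times I_W$ is again a coupling of $\Gamma$ with $\Lambda$. The functions $\lambda B\mapsto\Psi_V(\lambda^{-1}\omega)$ and $\gamma A\mapsto\Psi_W(\gamma^{-1}\omega)$ define a $(\Gamma\times\Lambda)$-equivariant map $\Omega'\to S$. Push the measure class of $\Omega'$ forward to $S$. Its image in $S/H$ contains the image of the $\Lambda$-invariant probability measure on $\Omega'/\Gamma$. That measure is $G$-invariant, because $\Lambda$ has dense image in $G$ and the stabilizer of a probability measure on a Borel $G$-space is closed. Similarly the image class on $S/G$ contains an $H$-invariant probability measure.

Convolving the class on $S$ with the Haar measure class of $H\times G$ makes it invariant and does not change these two images. Thus $S$ is a coupling of $H$ with $G$.
\end{proof}

\section{Weak amenability and treeings}\label{sec-wa}

Throughout this section, $\Lambda$ is a weakly amenable countable group and $B$ is an amenable commensurated subgroup. We set $G=\Lambda\sch B$ and $W=\Lambda/B$. Let $K<G$ be the closure of the image of $B$, with its normalized Haar measure.

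Weak amenability means that there are a constant $C_0$ and finitely supported functions $\varphi_n\to1$ pointwise on $\Lambda$, such that $\varphi_n(x^{-1}y)=\langle\xi_n(x),\eta_n(y)\rangle$ for vectors of squared norm at most $C_0$ in a Hilbert space. We may assume that everything is real and that $\varphi_n$ is symmetric.

\subsection{Almost invariant measures}

For a subgroup $C<\Lambda$, let $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the norms given by the trace of its group von Neumann algebra. We write $u_b$ for the canonical unitaries. The norm $\|\sum_bf(b)u_b\|_1$ is the norm of $f$ in the Fourier algebra of $C$. In particular it is at most $\|\xi\|\|\eta\|$ if $f$ is a finitely supported coefficient $\langle\xi,\sigma(\cdot)\eta\rangle$ of a unitary representation $\sigma$ of $C$.

The next proof follows the convexity argument of \cite{ozawa}, with the multiplier norm replaced by an average over cosets of $K$.

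\begin{lem}\label{lem-ozawa}
There are real, symmetric, finitely supported functions $\varphi_n\to1$ on $\Lambda$ such that $\|\sum_{b\in B}\varphi_n(b)u_b\|_1$ is bounded and
\[\Bigl\|\sum_{b\in B}(\varphi_n(x^{-1}by)-\varphi_n(b))u_b\Bigr\|_1\to0\quad\text{for all }x,y\in\Lambda.\]
\end{lem}

\begin{proof}
By a \textit{majorant} of a real symmetric function $\varphi$, we mean a bounded measurable family $(k_g)_{g\in G}$ of real kernels on $\Lambda$ such that both kernels $k_g(x,y)\pm\varphi(x^{-1}y)$ are positive semidefinite and $k_{\lambda g}(\lambda x,\lambda y)=k_g(x,y)$. We set
\[N(k)=\sup_{g\in G}\int_Kk_{hg}(e,e)\,dh.\]

For the functions in the definition of weak amenability, the kernel
\[\tfrac12\langle\xi_n(x),\xi_n(y)\rangle+\tfrac12\langle\eta_n(x),\eta_n(y)\rangle\]
satisfies the positivity condition and has diagonal at most $C_0$. The kernels with these two properties form a compact convex $\Lambda$-space. The action of $\Lambda$ on $G$ is induced from an action of $B$, and is therefore amenable. By the fixed point property \cite[Section 4.3]{zimmer}, $\varphi_n$ has a majorant with $N\leq C_0$.

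Consider all sequences of real, symmetric, finitely supported functions $\varphi_n\to1$ with majorants $k^n$. Let $\theta<\infty$ be the infimum of $\liminf N(k^n)$. By a diagonal argument, we fix a sequence with $N(k^n)\to\theta$.

Let $p$ be a finitely supported probability measure on $\Lambda$ whose image under $s\mapsto s^{-1}B$ is $B$-invariant. Every finite set lies in the support of such a measure. If $k$ is a majorant of $\varphi$, then $\tilde k_g(x,y)=\sum_{s,t}p(s)p(t)k_g(xs,yt)$ is a majorant of $\tilde\varphi(z)=\sum_{s,t}p(s)p(t)\varphi(s^{-1}zt)$. With $d_g(s,t)=k_g(s,s)+k_g(t,t)-2k_g(s,t)\geq0$, we have
\[\tilde k_g(e,e)=\sum_sp(s)k_{s^{-1}g}(e,e)-\frac12\sum_{s,t}p(s)p(t)d_g(s,t).\]
The average of the first sum over any coset $Kg$ is at most $N(k)$, because the law of $s^{-1}h$, with $s\sim p$ and $h$ uniform in $K$, is left $K$-invariant. On the other hand $\tilde\varphi_n\to1$, so that $\liminf N(\tilde k^n)\geq\theta$. Hence there are $g_n\in G$ with $\int_Kd^n_{hg_n}(s,t)\,dh\to0$ for all $s,t$ in the support of $p$. By a diagonal argument, we can arrange this for all $s,t\in\Lambda$.

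The two kernels $\frac12\bigl(\int_Kk^n_{hg_n}(x,y)\,dh\pm\varphi_n(x^{-1}y)\bigr)$ are positive semidefinite and left $B$-invariant. The direct sum of their GNS constructions gives a representation $\sigma_n$ of $B$, an equivariant map $\chi_n$ from $\Lambda$ to its space, and the operator $J=1\oplus(-1)$, with
\[\varphi_n(x^{-1}by)=\langle J\chi_n(x),\sigma_n(b)\chi_n(y)\rangle.\]
Since $\|\chi_n(e)\|^2\leq N(k^n)$ and $\|\chi_n(x)-\chi_n(e)\|\to0$ for every $x$, the lemma follows.
\end{proof}

\begin{lem}\label{lem-nu}
There are probability measures $\nu_n$ on $B$ which are asymptotically invariant in $\ell^1(B)$ under left and right translations and satisfy, for every $\lambda\in\Lambda$,
\[\sum_{b\in B\cap\lambda B\lambda^{-1}}|\nu_n(b)-\m(\lambda)^{-1}\nu_n(\lambda^{-1}b\lambda)|\to0.\]
\end{lem}

\begin{proof}
We suppress the index $n$, and write $\approx_i$ when the $\|\cdot\|_i$-distance tends to $0$. By taking conditional expectations and decomposing into cosets, we see that the conclusion of Lemma \ref{lem-ozawa} holds with $B$ replaced by any subgroup $C$ commensurable with $B$. We set
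\[h^C=\sum_{b\in C}\varphi(b)u_b,\qquad\zeta^C=|h^C|^{1/2}\in\ell^2(C).\]
The element $h^C$ is self-adjoint. The map $h\mapsto|h|^{1/2}$ is uniformly continuous from $\|\cdot\|_1$-bounded sets to $L^2$, by \cite{kosaki} and the Powers-St\o rmer inequality. Therefore
\begin{equation}\label{eq-conj}
u_\lambda\zeta^Bu_\lambda^*\approx_2\zeta^{\lambda B\lambda^{-1}}.
\end{equation}

Fix $C$, and write $h=h^C$, $\zeta=\zeta^C$ and $\eta=\zeta\,\mathrm{sgn}(h)$. For $b\in C$, we have $u_bh\approx_1h$ and hence $u_b|h|\approx_1|h|$. It follows that $u_b\zeta\approx_2\zeta$ and $u_b\eta\approx_2\eta$. Taking adjoints gives $\zeta u_b\approx_2\zeta$.

Let $C'<C$ have finite index $d$, with conditional expectation $E$. Put $\zeta'=E(\zeta)$ and $\eta'=E(\eta)$, and let $f$ be the sum of $u_b$ over representatives of $C/C'$. Then $\zeta\approx_2f\zeta'$, $\eta\approx_2f\eta'$ and $E(f^*f)=d$. Applying $E$ to the equations $\eta^*\eta=\zeta^*\zeta$ and $h=\eta^*\zeta$, we obtain $(\eta')^2\approx_1(\zeta')^2$ and $h^{C'}\approx_1d\,\eta'\zeta'$. Since $\zeta'\geq0$, it follows that $|\eta'|\approx_2\zeta'$ and $h^{C'}\approx_1d\,\eta'|\eta'|$. Thus
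\begin{equation}\label{eq-res}
\zeta^{C'}\approx_2[C:C']^{1/2}\,\zeta^C|_{C'}.
\end{equation}

We have $\|\zeta^B\|_2^2\geq\varphi(e)\to1$. Set $\nu(b)=|\zeta^B(b)|^2/\|\zeta^B\|_2^2$. The lemma follows from (\ref{eq-conj}) and from (\ref{eq-res}), applied to $C'=B\cap\lambda B\lambda^{-1}$ as a subgroup of $B$ and of $\lambda B\lambda^{-1}$.
\end{proof}

\subsection{Random sections}

\begin{prop}\label{prop-wa}
If $G$ is treeable, then $\Lambda$ is hyperfinite along $B$.
\end{prop}

\begin{proof}
We regard $\m$ as a function on $W$. Let $\mathcal S=\prod_{w\in W}w$ be the space of sections of $\Lambda\to W$, with the action $(\lambda\sigma)(w)=\lambda\sigma(\lambda^{-1}w)$. We first construct a $\sigma$-finite measure $\omega$ on $\mathcal S$ such that
\begin{equation}\label{eq-omega}
\omega(\lambda D)=\m(\lambda)\omega(D)\quad\text{and}\quad\omega(\{\sigma(w)=y\})=\m(w)\quad(y\in w).
\end{equation}

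For distinct $w,w'\in W$, choose transversals $T\subset w$ and $T'\subset w'$ for the action of $C=\Lambda_w\cap\Lambda_{w'}$. Then $|T|/|T'|=\m(w')/\m(w)$. Give each point of $C(T\times T')\subset w\times w'$ the weight $\m(w)/|T'|$. The marginals of this measure are the counting measures multiplied by $\m(w)$ and $\m(w')$. Make this choice for one pair in each $\Lambda$-orbit of ordered pairs, transport it by $\lambda$ with the factor $\m(\lambda)$, and symmetrize in $(w,w')$.

For every tree with vertex set $W$, there is a unique tree-indexed Markov measure on $\mathcal S$ having these measures as its marginals on the edges. Averaging it over an invariant random tree, we obtain $\omega$ satisfying (\ref{eq-omega}).

The action $\lambda(\sigma,t)=(\lambda\sigma,t/\m(\lambda))$ on $\mathcal S\times(0,\infty)$ preserves $\omega\times dt$. With $\nu_n$ from Lemma \ref{lem-nu}, the set $D_n=\{\,(\sigma,t)\mid t<\nu_n(\sigma(B))\,\}$ has measure $1$.

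Fix $\lambda$ and put $C=B\cap\lambda B\lambda^{-1}$. The image of $\omega$ under $\sigma\mapsto(\sigma(B),\sigma(\lambda B))$ is $C$-invariant. It is thus a combination of the counting measures on orbits $C(y_j,\lambda z_j)$ with $y_j,z_j\in B$, and the coefficients $t_j$ have sum $[B:C]$. The measure of $D_n\triangle\lambda D_n$ is
\[\sum_jt_j\sum_{b\in C}|\nu_n(by_j)-\m(\lambda)^{-1}\nu_n(\lambda^{-1}b\lambda z_j)|,\]
which tends to $0$ by Lemma \ref{lem-nu} and dominated convergence.

We now use correlated sampling, as in \cite{kt}. Take a Poisson point process on $\mathcal S\times(0,\infty)\times(0,\infty)$ with the product intensity. Let each $x\in\Lambda$ choose the point of the process in $xD_n\times(0,\infty)$ with the least last coordinate. Partition $\Lambda$ according to the chosen points. This random partition is invariant. The probability that $e$ and $\lambda$ lie in one cell is the ratio of the measures of $D_n\cap\lambda D_n$ and $D_n\cup\lambda D_n$, which tends to $1$.

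Finally, send $y\in B$ to $\sigma(B)$, where $\sigma$ is the section chosen by $y$. This random map $B\to B$ has $B$-invariant law, so by mass transport its fibers have expected size $1$. It is constant on the intersection of each cell with $B$. Hence these intersections are finite, and by invariance the same holds for every coset.
\end{proof}

\section{Splitting along commensurated subgroups}\label{sec-split}

\begin{thm}\label{thm-split}
Let $\Lambda$ be a countable group which is hyperfinite along an infinite commensurated subgroup $B$, and let $G=\Lambda\sch B$. Then $\Lambda$ is measure equivalent to $\hat G=G\ltimes\R$.
\end{thm}

We will construct a random function $\Lambda\to\R$ which lays out each coset $w$ on the line with spacing about $\m(w)$. It is obtained by packing finite pieces of $w$ into longer and longer intervals. The packings for neighboring cosets have to agree most of the time, and Subsection \ref{subsec-pack} provides a rule with this stability. Theorem \ref{thm-split} is proved in Subsection \ref{subsec-general} and applied in Subsection \ref{subsec-app}.

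\subsection{Stable packings}\label{subsec-pack}

Fix $u\in\R/\Z$. By a \textit{dyadic length} we mean a number $2^{k+u}$ with $k\in\Z$. By a \textit{dyadic interval} we mean an interval $[jt,(j+1)t)$ with $t$ a dyadic length and $j\geq0$ an integer.

Suppose that we have a countable set of items $i$, each with a dyadic length $|i|$. Take independent uniform random variables: a priority for each item $i$, and a weight for each pair $(i,J)$ with $J$ a dyadic interval of length $|i|$.

Let $\cala$ be a finite set of items of total length $\|\cala\|\leq\ell$. We pack it into $[0,\ell)$ as follows. Treat the items in order of decreasing length, with ties broken by priority. Put each item $i$ on the free dyadic interval $J\subset[0,\ell)$ of length $|i|$ for which the weight of $(i,J)$ is least. Such an interval exists, because the occupied set is a union of dyadic intervals of length $|i|$ and has measure at most $\ell-|i|$.

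\begin{lem}\label{lem-pack}
The following assertions hold:
\begin{enumerate}
\item[(i)] Suppose $\|\cala\|,\|\cala'\|\leq(1-\ve)\ell$ and $i\in\cala\cap\cala'$. Then the probability that $i$ gets different places in the two packings is at most $\|\cala\triangle\cala'\|/(\ve\ell)$.
\item[(ii)] Suppose $\ell=jt$, where $j\geq2$ is an integer and $t$ is a dyadic length with $|i|\leq t$ for all $i\in\cala$. Then any two items of $\cala$ are put in the same maximal dyadic subinterval of $[0,\ell)$ with probability at least $1/4$.
\end{enumerate}
\end{lem}

\begin{proof}
For assertion (i), by passing through $\cala\cap\cala'$, we may assume $\cala'=\cala\sqcup\{i_0\}$. Run the two procedures together. They agree until $i_0$ is placed. We claim that afterwards the occupied set for $\cala'$ contains that for $\cala$, so that the difference has measure $|i_0|$. Indeed, let the next item go to $J$ in the packing of $\cala$. If $J$ is free in the packing of $\cala'$, then the item goes to $J$ there too. Otherwise $J$ is contained in the difference. In both cases the inclusion persists.

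When $i$ is treated, its interval $J$ is conditionally uniform among free intervals of total length at least $\ve\ell$. It therefore lies in the difference with probability at most $|i_0|/(\ve\ell)$.

For assertion (ii), note that the law of the packing is invariant under permutations of the $j$ intervals of length $t$. Hence the two items lie either in the same one or in a uniformly random pair of them. The longest dyadic subinterval consists of $j'\geq(j+1)/2$ of them, and $j'(j'-1)/(j(j-1))\geq1/4$.
\end{proof}

\subsection{A general splitting result}\label{subsec-general}

We keep the notation in Theorem \ref{thm-split}. Take independent partitions as in the definition of hyperfiniteness along $B$, with summable errors on an exhaustion of $\Lambda$. Let $Q_k$ be the common refinement of those of index at least $k$. Then $(Q_k)$ is an invariant random sequence of coarser and coarser partitions, their cells meet the cosets of $B$ in finite sets, and $\bigcup_kQ_k(e)=\Lambda$ almost surely.

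For $C\subset\Lambda$ and $w\in\Lambda/B$, we set
\[a(C,w)=\m(w)\,|C\cap w|.\]

\begin{lem}\label{lem-size}
For fixed $\lambda\in\Lambda$ and $j$, as $k\to\infty$, we have in probability
\[\frac{a(Q_k(e),\lambda B)}{a(Q_k(e),B)}\to1\quad\text{and}\quad\max_{C\in Q_j,\ C\subset Q_k(e)}\frac{a(C,B)}{a(Q_k(e),B)}\to0.\]
\end{lem}

\begin{proof}
Put $D=Q_k(e)$, $N=|D\cap B|$ and $N'=|D\cap\lambda B|$. For fixed $g\in\Lambda$, apply (\ref{eq-mtp}) to the indicator of the event $yg\notin Q_k(y)$. It shows that the number of $y\in D\cap(B\cup\lambda B)$ with $yg\notin D$ is $o(N+N')$ in probability.

Let $B'=B\cap\lambda B\lambda^{-1}$. The sets $B$ and $\lambda B$ consist of $[B:B']$ and $[\lambda B\lambda^{-1}:B']$ right cosets of $B'$, respectively. These cosets are right translates of each other, so the sizes of their intersections with $D$ differ by $o(N+N')$. Hence $N-\m(\lambda)N'=o(N+N')$, which is the first assertion.

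By (\ref{eq-mtp}), the expectation of $\sum_C(|C\cap B|/N)^2$ equals that of $|Q_j(e)\cap B|/N$. This tends to $0$ because $B$ is infinite. The second assertion follows.
\end{proof}

Let $u\in\R/\Z$ be uniform and independent of the partitions. Put $r_0=1$ and $r_{n+1}=(1+2^{-n})^2r_n$, and let $r=\lim r_n<\infty$. If $C\cap w$ is finite and nonempty, let $\ell_n(C,w)$ be the least number $jt\geq r_na(C,w)$ with $t$ a dyadic length and $j$ an integer in $[2^n,2^{n+1})$. If $C\cap w=\emptyset$, let $\ell_n(C,w)=0$. Then
\begin{equation}\label{eq-ell}
r_n\,a(C,w)\leq\ell_n(C,w)\leq(1+2^{-n})r_n\,a(C,w)\leq r\,a(C,w).
\end{equation}
Two given numbers $s\leq s'$ are rounded differently with probability at most $2^n\log_2(s'/s)$.

Let $P_0$ be the partition into singletons. By Lemma \ref{lem-size}, we can inductively choose a subsequence $(P_n)_{n\geq1}$ of $(Q_k)$ such that for every $\lambda\in\Lambda$ and all large $n$, each of the following holds with probability at least $1-8^{-n}$:
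\begin{enumerate}
\item[(a)] $\lambda\in P_n(e)$ and $\ell_n(P_n(e),B)=\ell_n(P_n(e),\lambda B)$.
\item[(b)] $\ell_n(C,B)\leq2^{-n-2}\,\ell_{n+1}(P_{n+1}(e),B)$ for every cell $C\subset P_{n+1}(e)$ of $P_n$.
\end{enumerate}

An \textit{item of level $n$} is a pair $(C,I)$ of a cell $C$ of $P_n$ and a dyadic interval $I$. Its length is that of $I$. Conditionally on the partitions and $u$, we take independent priorities and weights for all items of all levels. The same variables will be used for all cosets.

For a cell $D$ of $P_{n+1}$ and a coset $w$ meeting $D$, let $\cala_n(D,w)$ be the finite set of items $(C,I)$ of level $n$ such that $C\subset D$ and $I$ is a maximal dyadic subinterval of $[0,\ell_n(C,w))$. By (\ref{eq-ell}),
\begin{equation}\label{eq-slack}
\|\cala_n(D,w)\|\leq(1-2^{-n-1})\,\ell_{n+1}(D,w).
\end{equation}
We pack $\cala_n(D,w)$ into $[0,\ell_{n+1}(D,w))$ by the rule of Subsection \ref{subsec-pack}.

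For $x\in\Lambda$, we define dyadic intervals $J_n(x)\subset[0,\ell_n(P_n(x),xB))$ inductively. Set $J_0(x)=[0,\ell_0(\{x\},xB))$. Given $J_n(x)$, let $i_n(x)=(P_n(x),I)$ be the item in $\cala_n(P_{n+1}(x),xB)$ with $J_n(x)\subset I$. Let $J_{n+1}(x)$ be the image of $J_n(x)$ under the translation carrying $I$ to its place in the packing. Let $\beta_n(x)$ be the left endpoint of $J_n(x)$. Distinct points of one cell of $P_n$ in one coset have disjoint intervals $J_n$.

\begin{lem}\label{lem-conv}
Almost surely, for every $\lambda\in\Lambda$, we have $i_n(\lambda)=i_n(e)$ for all large $n$, and $\beta_n(\lambda)-\beta_n(e)$ is eventually constant.
\end{lem}

\begin{proof}
Fix $\lambda$. Put $D=P_{n+1}(e)$, $\cala=\cala_n(D,B)$ and $\cala'=\cala_n(D,\lambda B)$. Call $y\in B$ \textit{bad} if $\ell_n(P_n(y),w)\neq\ell_n(P_n(y),B)$ for one of the finitely many cosets $w\subset B\lambda B$. By (a) and (\ref{eq-mtp}), the expected proportion of bad points in $D\cap B$ is $O(8^{-n})$. By (\ref{eq-ell}), $\|\cala\setminus\cala'\|$ is at most $r\,\ell_{n+1}(D,B)$ times this proportion. The same argument based at $\lambda$ bounds $\|\cala'\setminus\cala\|$.

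Let $E_n$ be the event that (a) holds for $n$ and $n+1$, (b) holds for $n$, and
\[\|\cala\triangle\cala'\|\leq4^{-n}\ell_{n+1}(D,B).\]
This event depends only on the partitions and $u$. By Markov's inequality, its complement has probability $O(2^{-n})$.

On $E_n$, both $i_n(e)$ and $i_n(\lambda)$ belong to $\cala\cap\cala'$, and the two sets are packed into the same interval. These two items are determined by the partitions, $u$ and the variables of levels less than $n$. Condition on these data. By Lemma \ref{lem-pack} (i) and (\ref{eq-slack}), each of the two items gets the same place in both packings, except with probability $O(2^{-n})$. Almost surely this holds for all large $n$.

By (b) and Lemma \ref{lem-pack} (ii), the packing of $\cala$ puts the two items in the same maximal dyadic subinterval with conditional probability at least $1/4$ on $E_n$. By the conditional Borel-Cantelli lemma, this happens infinitely often. Hence $i_n(e)=i_n(\lambda)$ for arbitrarily large $n$. For such a large $n$, the intervals $J_n(e)$ and $J_n(\lambda)$ are moved by the same translation, and $i_{n+1}(e)=i_{n+1}(\lambda)$. The lemma follows by induction.
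\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}]
Let $\Lambda$ act on $\R^\Lambda$ by $(\lambda f)(x)=\m(\lambda)f(\lambda^{-1}x)$. Let $X$ be the quotient of $\R^\Lambda$ by the constants, identified with $\{f(e)=0\}$. Let $\mu$ be the law on $X$ of
\[\beta=\lim_n\,(\beta_n-\beta_n(e)).\]
An element $\lambda$ acts on our random data by translating the partitions, adding $\log_2\m(\lambda)$ to $u$, and dilating all intervals by $\m(\lambda)$. This preserves their law and replaces $\beta_n$ by $\lambda\beta_n$. Hence $\mu$ is $\Lambda$-invariant.

The values of $\beta$ at distinct points of $B$ differ by at least $1$. They have no maximum and no minimum, since an invariant random function on the infinite group $B$ cannot single out a point. Let $d$ be the distance from $\beta(e)$ to the next larger value on $B$.

We show that $\EE[d]<\infty$. For $y\in B$, let $d_n(y)$ be the distance from $\beta_n(y)$ to the next larger value of $\beta_n$ on $P_n(y)\cap B$, or $0$ if there is none. By (\ref{eq-ell}) and (\ref{eq-mtp}), we have $\EE[d_n(e)]\leq r$. For large $n$, the point $e$ and its successor belong to one item, and all points of $B$ in that item move together from then on. Therefore $d_n(e)=d$ for large $n$, and $\EE[d]\leq r$ by Fatou's lemma.

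Identify $\R^\Lambda$ with $X\times\R$ via $f\mapsto(f-f(e),f(e))$. Then
\[\lambda(x,s)=(\lambda x,\ \m(\lambda)s+\m(\lambda)x(\lambda^{-1})).\]
The set $Z=\{\,(x,s)\mid-d(x)<s\leq0\,\}$ consists of the functions whose largest nonpositive value on $B$ is taken at $e$. It is thus a fundamental domain for $B$, and its measure is $\EE[d]$.

The formula $\alpha(\lambda,x)=(\lambda,\m(\lambda)x(\lambda^{-1}))$ defines a cocycle $\Lambda\times X\to\hat G$. Let $\Lambda$ act on $X\times\hat G$ by $\lambda(x,h)=(\lambda x,\alpha(\lambda,x)h)$, and let $\hat G$ act by right multiplication. These actions commute and preserve the product of $\mu$ and the Haar measure. As a $\Lambda$-space, $X\times\hat G$ is $\R^\Lambda\times G$. If $K$ denotes the closure of the image of $B$ in $G$, then $Z\times K$ is a fundamental domain for $\Lambda$ of finite measure. Thus $X\times\hat G$ is a coupling.
\end{proof}

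\subsection{Applications}\label{subsec-app}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\Gamma=\bs(p,q)$ act on its Bass-Serre tree $T$, and let $T^{(2)}$ be the set of oriented paths of length two in $T$. Since the action is non-elementary, $H_b^2(\Gamma,\ell^2(T^{(2)}))\neq0$ by Monod-Shalom \cite{ms-note}, \cite{ms-jdg}. There are finitely many orbits in $T^{(2)}$, so the stabilizer $A$ of some path satisfies $H_b^2(\Gamma,\ell^2(\Gamma/A))\neq0$.

The subgroup $A$ is infinite cyclic and commensurated. The completion $H=\Gamma\sch A$ is a quotient of the closure of $\Gamma$ in $\mathrm{Aut}(T)$ by a compact normal subgroup. It is therefore nonamenable, nonunimodular and treeable. The group $\Gamma$ is weakly amenable \cite{cv}, and weak amenability is invariant under measure equivalence \cite{jol}. Thus (1) implies (3) by Theorem \ref{thm-rigid}.

Assume (3) and put $G=\Lambda\sch B$. The subgroup $B$ is infinite because $\m$ is nontrivial. The group $G$ is nonamenable, because otherwise $\Lambda/B$ would carry an invariant mean and $\Lambda$ would be amenable. By Theorem \ref{thm-gpttw}, $G$ and $H$ are measure equivalent. By Proposition \ref{prop-wa} and Theorem \ref{thm-split}, $\Lambda$ and $\Gamma$ are measure equivalent to $\hat G$ and $\hat H$, respectively. Condition (2) follows from Lemma \ref{lem-hat}. Finally (2) implies (1).
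\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-product}]
Let $\Gamma=H\times\Z$ and $A=\Z$. Then $\Gamma\sch A=H$, and $H_b^n(\Gamma,\ell^2(H))=H_b^n(H,\ell^2(H))$ since $\Z$ is amenable. Pulling back random partitions of $\Z$ into long intervals shows that $\Gamma$ is hyperfinite along $A$. The ``only if'' part thus follows from Theorem \ref{thm-rigid} and Lemma \ref{lem-transfer}.

Conversely, if $B$ is as in the theorem, then $\Lambda$ is measure equivalent to $\hat H=H\times\R$ by Theorem \ref{thm-split} and Lemma \ref{lem-hat} (i). This group contains $\Gamma$ as a lattice.

If $H$ is free, then $\Gamma$ is weakly amenable and every lcsc group measure equivalent to $H$ is treeable. The last assertion hence follows from \cite{jol} and Proposition \ref{prop-wa}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
The image of $\m$ is a nontrivial subgroup of the free abelian group $\Q_+^*$. Assertion (i) follows.

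For assertion (ii), take $B$ from Theorem \ref{thm-rigid} and suppose that $\Lambda$ is linear in characteristic zero. By the Tits alternative, $B$ is virtually solvable. The identity component of its Zariski closure is then solvable and normalized by $\Lambda$. Its intersection with $\Lambda$ is an amenable normal subgroup which virtually contains $B$, and is commensurable with $B$ by Theorem \ref{thm-rigid} (iii). Since $\m$ depends only on the commensurability class of $B$, it is trivial. This is a contradiction.

For assertion (iii), put $N=\ker\m$ and let $G_0$ be the kernel of the modular function of $G=\Lambda\sch B$. The group $G_0$ is open, unimodular, nonamenable and treeable, and $N\sch B$ is its quotient by a compact normal subgroup. Conjugation by an element of $G\setminus G_0$ scales the Haar measure of $G_0$ nontrivially. If $G_0$ were measure equivalent to $F_2$, then $F_2$ would have a self-coupling of index different from $1$, contrary to Gaboriau's theorem \cite{gaboriau}. By Theorem \ref{thm-gpttw}, $G_0$ is measure equivalent to $F_\infty$. Since $N$ is weakly amenable, Theorem \ref{thm-product} and Lemma \ref{lem-hat} (ii) show that $N$ is orbit equivalent to $F_\infty\times\Z$.
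\end{proof}

\end{document}
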